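\documentclass{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\hE}{\widehat{E}}
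\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\KS}{\mathrm{KS}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}

\title{Normal degeneracy divisors and Feigin--Odesskii Poisson brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a generically symplectic Poisson structure on $\PP^{2n}$ has a normal degeneracy divisor if and only if it belongs to Feigin and Odesskii's family $q_{2n+1,1}$. Pym proved this on $\PP^4$, assuming in addition that every singular point is elliptic. We show that a normal degeneracy divisor is always log canonical, and is locally a weighted cone over its minimal log canonical centre. It follows that ellipticity is automatic in dimension four, although it can fail in higher dimensions. The classification then comes from a self-dual family of complexes on an elliptic curve, which we construct from the divisor.
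\end{abstract}

\tableofcontents

\section{Introduction}

Poisson structures on complex projective space have been classified only up to dimension three. In higher dimensions, much attention has gone to the log symplectic ones: the Poisson structures $\sigma$ on a $2n$-fold $X$ whose Pfaffian $\sigma^n$ cuts out a reduced hypersurface $D$, the degeneracy divisor. One expects the singularities of $D$ to control $\sigma$. For instance, Lima and Pereira~\cite{LP} showed that if $X$ is a Fano manifold of Picard rank one and dimension at least four, and $D$ has simple normal crossings, then $\sigma$ is a toric structure on projective space.

On a Fano manifold of dimension at least four, $D$ is always singular along a locus of codimension at most three in $X$~\cite{GP}. So the singular locus is as small as possible exactly when $D$ is normal. The basic examples are the structures $q_{2n+1,1}$ of Feigin and Odesskii~\cite{FO89,FO98} on $\PP^{2n}$. For these, $D$ is the secant hypersurface of an elliptic normal curve, which is normal~\cite{vBH,GP}. Pym called a normal singular point elliptic if it satisfies a transversality condition involving the modular vector field, and proved the following

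\begin{theorem}[\cite{Pym}]\label{thm:pym}
If all singular points of a log symplectic structure on $\PP^4$ are elliptic, then the structure belongs to the family $q_{5,1}$.
\end{theorem}

Since then, Pym and Schedler~\cite{PS} have computed the deformations of $q_{2n+1,1}$, Harder~\cite{Harder} has studied the Hodge theory of fourfolds with elliptic singularities, and Matviichuk, Pym and Schedler~\cite{MPS} have described the deformations of log symplectic structures with normal crossings. Our main result removes both the ellipticity hypothesis and the restriction on the dimension from Theorem~\ref{thm:pym}.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and let $\sigma$ be a Poisson structure on $\PP^{2n}$ whose Pfaffian is nonzero and defines a normal hypersurface. Then $\sigma$ is isomorphic to a member of Feigin and Odesskii's family $q_{2n+1,1}$.
\end{theorem}

Thus every other generically symplectic Poisson structure on projective space has a degeneracy divisor that is singular in codimension at most two in $\PP^{2n}$. The first step of the proof is a local structure theorem, proved in Section~\ref{sec:local}.

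\begin{theorem}\label{thm:local}
Let $X$ be a quasi-projective log symplectic manifold with normal degeneracy divisor $D$.
\begin{enumerate}
\item The pair $(X,D)$ is log canonical.
\item The minimal log canonical centre $Y$ through a singular point $p\in D$ is smooth at $p$. Near $p$, it is the fixed locus of a Hamiltonian $\CC^\times$-action with positive weights on the normal bundle.
\item If $Y$ has codimension three in $X$, then $p$ is elliptic. In particular, if $\dim X=4$, then every singular point of $D$ is elliptic.
\end{enumerate}
\end{theorem}

So each component of the singular locus has one of the simple elliptic types $\tE_6$, $\tE_7$ or $\tE_8$. The difficulty in higher dimensions is that components of different types can meet, as Example~\ref{ex:node} shows, and that no normal form is available at the deeper points. We need detailed information only in codimension at most five. In Section~\ref{sec:proj}, we use it to show that a resolution of $D\subset\PP^{2n}$ has an elliptic curve $E$ as its Albanese variety, and that type $\tE_8$ does not occur. In Section~\ref{sec:FO}, we build a family of self-dual complexes on the dual curve, parametrized by $E\times\CC^{2n+1}$. Its deformation complex agrees with the anchor map of the Poisson structure outside codimension four, and a depth argument extends the agreement to all points. At the origin of $\CC^{2n+1}$, this forces $D$ to be the determinantal hypersurface of a pair of stable bundles.

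The last step reverses the modular construction of the Feigin--Odesskii structures~\cite{FO98,Pol98,HP}, which starts from a family of complexes on an elliptic curve and produces a Poisson structure. From~\cite{Pym}, the proof of Theorem~\ref{thm:main} uses only the local results recalled in Section~\ref{sec:basic}.

\begin{remark}
The main theorem of~\cite{Pym} also treats some other Fano fourfolds. In Corollary~\ref{cor:fourfolds} we remove the ellipticity hypothesis for those as well, and correct the statement for cubics. We do not classify normal degeneracy divisors on arbitrary Fano manifolds.
\end{remark}

\section{Basic definitions and examples}\label{sec:basic}

\subsection{Log symplectic manifolds}

In this section and the next, $X$ is a smooth quasi-projective variety of dimension $2n$, and $\sigma$ is an algebraic Poisson structure whose Pfaffian defines a normal divisor $D$. Local statements refer to the analytic topology. We write $S$ for the reduced singular locus of $D$, $\rho:\tD\to D$ for a projective resolution, and $\sK$ for canonical or dualizing sheaves.

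The inverse of $\sigma$ is a closed two-form $\omega$ with a logarithmic pole on $D$. Its residue $\alpha$ is a closed one-form on $D\setminus S$ that defines the symplectic foliation there. Hamiltonian vector fields are defined by $i_{H_g}\omega=dg$. Contracting $\sigma^n$ with a local volume form gives an equation $f$ for $D$. Up to sign, the \defn{modular vector field} is $Z=H_{\log f}$, and it satisfies $\alpha(Z)=-1$. A point of $S$ is \defn{elliptic} if its symplectic leaf has codimension four in $X$ and $Z$ is not tangent to the leaf there.

We will use the following four results.
\begin{itemize}
\item[(F1)] \cite{GP}, \cite[\S3.1]{Pym}. The structure sheaf of the singular scheme of $D$ has a canonical resolution
\[
0\to\sK_X^2\to\sK_X\otimes\sA^\vee\to\sK_X\otimes\sA\to\sO_X,
\]
where $\sA$ is an extension of $\sT_X$ by $\sO_X$. This scheme is Cohen--Macaulay of pure codimension three, and has class $c_1c_2-c_3$ if $X$ is projective.
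\item[(F2)] \cite{Saito80}, \cite[\S3.2]{Pym}. The logarithmic one-forms are generated by $df/f$ and the holomorphic forms. Hence the vector fields tangent to $D$ are generated by $Z$ and the Hamiltonian vector fields.
\item[(F3)] \cite[\S3.2]{Pym}. Near a point of $S$, the form $\omega$ has no logarithmic primitive. Hence $\alpha$ is not the differential of a holomorphic function there.
\item[(F4)] \cite[\S4.1]{Pym}. Near an elliptic point, $X$ is the product of a symplectic manifold and $\CC^4$ with the form
\[
\kappa^{-1}\,d\log f\wedge dw+\mathrm{const}\cdot f^{-1}\,i_{\Eu}(dx\wedge dy\wedge dz),\qquad \Eu=ax\partial_x+by\partial_y+cz\partial_z.
\]
Here $f(x,y,z)$ is quasi-homogeneous of degree $\kappa=a+b+c$ with an isolated critical point. The weights are $(1,1,1)$, $(1,1,2)$ or $(1,2,3)$, giving the types $\tE_6,\tE_7,\tE_8$. The singular scheme has length $8$, $9$ or $10$ along $S$, respectively.
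\end{itemize}

In (F4) we have $H_w=\Eu$. The minimal resolution of the surface $f=0$ has as its \defn{exceptional curve} the elliptic curve $C=\{f=0\}\subset\PP(a,b,c)$, and $\alpha$ restricts to a nonzero form on $C$. In type $\tE_8$, the curve has a distinguished point $o=\{x=0\}$. The form $\theta=dw|_S$ is independent of the coordinates, since it annihilates the leaves and $\theta(Z)=-\kappa$. Together with the symplectic form of the leaves, it gives a canonical volume form on the elliptic locus. The normal form also gives
\begin{itemize}
\item[(F5)] If a Hamiltonian vector field vanishes at an elliptic point, its eigenvalues on the normal space of $S$ are proportional to $(a,b,c)$.
\end{itemize}

Beyond dimension four, normal singular points need not be elliptic.

\begin{example}\label{ex:node}
Let $F=z^2-4y^3+g_2x^4y+g_3x^6$ be the Weierstrass equation of an elliptic curve $E$, parametrized by $(1:\wp(t):\wp'(t))$. Let $\omega_0$ be a form as in (F4) with polar divisor $F=0$, with constants and $w$ scaled so that its residue is $dw-dt$. For $h\in E\setminus\{0\}$, put
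\[
\phi(w,h,x,y,z,s)=(w,\ x,\ \wp(h)x^2+sy,\ \wp'(h)x^3+sz).
\]
Then $\phi^*F=sf$, where
\[
f=2\wp'(h)x^3z-(12\wp(h)^2-g_2)x^4y+s(z^2-12\wp(h)x^2y^2)-4s^2y^3.
\]
The closed form $\omega=\phi^*\omega_0-d\log s\wedge(dw-dh)$ has no pole along $s=0$, and $f\omega^3$ is a volume form. So $\omega$ is log symplectic. Its degeneracy divisor is normal, with an $\tE_8$ component $x=y=z=0$ that meets an $\tE_7$ component $x=z=s=0$.
\end{example}

\subsection{Log canonical centres}

We follow~\cite{Kol13} for singularities of pairs. If $(X,D)$ is log canonical, a \defn{place} is a divisor over $X$ of log discrepancy zero, and a \defn{centre} is the image of a place in $X$. Codimensions of centres are always taken in $X$. There are finitely many centres, and an intersection of centres is a union of centres. Through each point $p\in D$ there is a unique minimal centre, which is normal at $p$~\cite{Ambro}. Working in an \'etale neighbourhood, one sees that it lies in every local branch of every centre through $p$. Unions of centres are Du Bois~\cite{KK}. For a centre $Y$, we write $Y^\circ\subset Y$ for the open set of points at which $Y$ is minimal.

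\section{Local structure of normal degeneracy divisors}\label{sec:local}

\subsection{Log canonicity}

For surfaces, the next lemma is contained in the work of van Straten and Steenbrink~\cite{vSS}.

\begin{lemma}\label{lem:extend}
A closed regular one-form $\beta$ on $D\setminus S$ is holomorphic on $\tD$.
\end{lemma}

\begin{proof}
Otherwise, choose a polar divisor whose image in $D$ has the largest dimension $e$. Cut $\tD$ by $e$ general hyperplanes pulled back from $D$, and then by general very ample divisors, until a surface remains. Since $\beta$ is closed, its leading polar term is conormal to the polar divisor, so the pole survives. On the surface, $\beta$ has poles along a nonempty set of compact curves $\Gamma_i$ contracted by $\rho$. Their intersection matrix is negative definite.

The residues $c_i$ satisfy $\sum c_i[\Gamma_i]=0$ in cohomology, so they vanish. Hence $\beta$ has local meromorphic primitives, unique up to constants. Let $\Gamma$ be their polar divisor. Their polar parts give a nonzero section of $\sO(\Gamma)|_{\Gamma_i}$ for each $i$. Thus $\Gamma^2\ge0$, a contradiction.
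\end{proof}

\begin{proposition}\label{prop:lc}
Let $b:\tX\to X$ be a log resolution of $(X,D)$ obtained by blowing up smooth subvarieties lying over $S$. Then $b^*\omega$ is logarithmic, and its residue on each component of $b^{-1}(D)$ is holomorphic. Consequently $(X,D)$ is log canonical, $S$ is the union of the centres of codimension at least two, and $S$ is Cohen--Macaulay.
\end{proposition}

\begin{proof}
Let $F_0=\tD$ be the strict transform, let $F_1,\dots,F_k$ be the exceptional divisors, and consider the residue sequence
\[
0\to\Omega^2_{\tX}\to\sum_{i\ge0}\Omega^2_{\tX}(\log F_i)\to\bigoplus_{i\ge0}\Omega^1_{F_i}\to0 .
\]
We claim that the connecting map $\bigoplus_{i\ge1}b_*\Omega^1_{F_i}\to R^1b_*\Omega^2_{\tX}$ is surjective. For the blowup of one smooth subvariety $B$, it is the standard isomorphism $\Omega^1_B\cong R^1b_*\Omega^2$. In general, write $b=b'\circ b''$, where $b''$ is the last blowup, along $B$. There is an exact sequence
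\[
0\to R^1b'_*\Omega^2\to R^1b_*\Omega^2\to b'_*\Omega^1_B .
\]
The forms on $F_k$ surject onto the last term. The first term is covered by induction, because pullback by $b''$ preserves the middle sheaf of the residue sequence. This proves the claim.

By Lemma~\ref{lem:extend}, $\alpha$ is holomorphic on $F_0$. By the claim, locally on $X$ there is a section $\omega'$ of the middle sheaf with residue $\alpha$ on $F_0$. Then $\omega-\omega'$ is holomorphic off $S$, and hence everywhere on $X$. This proves the first assertion. In particular $b^*\omega^n$ has only simple poles, so $(X,D)$ is log canonical.

Near a rational singularity, a closed one-form on a resolution is the differential of a function. So by (F3), no point of $S$ is a rational singularity of $D$, and $(X,D)$ is not purely log terminal at any such point. Thus $S$ is the stated union of centres, and it is Du Bois. Ma, Schwede and Shimomoto~\cite[Key Lemma]{MSS} show that $H^i_{\mathfrak m}(R)\to H^i_{\mathfrak m}(R_{red})$ is surjective for all $i$ when $R$ is a local ring essentially of finite type over $\CC$ and $R_{red}$ is Du Bois. By (F1), $S$ is therefore Cohen--Macaulay.
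\end{proof}

\subsection{Conical charts}

\begin{lemma}\label{lem:circle}
Let $\sO_{X,p}=\fa_0\supsetneq\fa_1\supset\fa_2\supset\cdots$ be ideals such that each power of the maximal ideal $\mathfrak m$ contains some $\fa_k$. Let $\xi$ be a vector field with $(\xi-k)\fa_k\subset\fa_{k+1}$ for all $k$. Then in suitable coordinates $\xi=\sum_{i=1}^m a_ix_i\partial_{x_i}$ with $a_i\in\ZZ_{>0}$, and $\fa_1=(x_1,\dots,x_m)$.
\end{lemma}

\begin{proof}
The field $\xi$ vanishes at $p$, and acts diagonalizably on each $\sO/\mathfrak m^j$ with eigenvalues in $\ZZ_{\ge0}$. So its flow at time $2\pi\sqrt{-1}$ is the identity, and we can linearize the resulting circle action. Functions of positive weight lie in $\xi(\sO)\subset\fa_1$. A function of weight zero in $\fa_1$ lies in every $\fa_k$, and so vanishes.
\end{proof}

\begin{theorem}\label{thm:cone}
Let $Y$ be the minimal centre through $p\in S$. There are coordinates $(u,x_1,\dots,x_m)$ near $p$ and a function $w$ such that $Y=\{x=0\}$ and $H_w=\sum a_ix_i\partial_{x_i}$ with $a_i\in\ZZ_{>0}$.
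\end{theorem}

\begin{proof}
Shrink $X$ around $p$. By tie-breaking~\cite[\S8.7]{Kol07}, a small perturbation of $D$ gives a log canonical pair with a single place $F$, which has centre $Y$ and is also a place of $(X,D)$. By~\cite[Corollary~1.4.3]{BCHM} we can extract it. We obtain a projective birational morphism $X'\to X$ with exceptional divisor $F$, such that $(X',F)$ is purely log terminal and $-F$ is relatively ample. Then $F$ has rational singularities and is of Fano type over $Y$. By Kawamata--Viehweg vanishing, the derived direct image of $\sO_F$ is $\sO_Y$.

Replace $F$ by its strict transform on a resolution as in Proposition~\ref{prop:lc} that dominates $X'$. By the exponential sequence, the fibre of $F$ over $p$ has no first cohomology. The residue of $\omega$ on $F$ is closed and holomorphic, so near this fibre it equals $dw$ for a function $w$ on $Y$. Extend $w$ to $X$.

At a general point of $F$, with local equation $t$, we have $\omega=d\log t\wedge dw$ modulo holomorphic forms. As $F$ is a place, $\omega$ is nondegenerate as a logarithmic form there. Hence $H_w\equiv t\partial_t$ modulo $t\cdot\sT(-\log F)$. So $(H_w-k)\fa_k\subset\fa_{k+1}$ for the ideals $\fa_k=\{\ord_F\ge k\}$. Here $\fa_1$ is the ideal of $Y$. Since $-F$ is relatively ample on $X'$, the algebra $\bigoplus\fa_k$ is finitely generated, and so each power of $\fa_1$ contains some $\fa_k$. Now apply Lemma~\ref{lem:circle}.
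\end{proof}

Shrinking $Y$ to a ball, we extend $\sigma$ by homogeneity to $Y\times\CC^m$, and call this a \defn{conical chart}. Every point of the chart is equivalent under $\CC^\times$ to a point near $Y$. In these coordinates the Pfaffian is a family $f_u(x)$ of quasi-homogeneous polynomials of degree $\kappa=\sum a_i$. The functions of weight zero form a Poisson subalgebra $\sO_Y$, which contains $w$. In particular $\dim Y\ge1$. If $g$ is a Casimir of $\sO_Y$, then $H_g$ is tangent to the fibres $\CC^m$ and has weight zero, so it is complete.

\subsection{Centres of codimension three}

\begin{proposition}\label{prop:codim3}
If the minimal centre $Y$ through $p$ has codimension three, then $p$ is elliptic.
\end{proposition}

\begin{proof}
In a conical chart, $D\setminus Y$ is smooth. So for general $u$, the polynomial $f_u$ has an isolated critical point, and it is simple elliptic~\cite{Saito74}. Let $C_u$ be the corresponding curve, with its one-form $\eta_u=\Res(i_{\Eu}dx/f_u)$. The only logarithmic two-forms of weight zero on such a fibre are the multiples of $i_{\Eu}dx/f_u$. Hence $\omega$ restricts to $\gamma(u)\,i_{\Eu}dx/f_u$, and $\gamma$ is holomorphic on all of $Y$ because $f\omega$ is holomorphic. Thus $\alpha|_{C_u}=\gamma(u)\eta_u$, and $\gamma\not\equiv0$ by (F3).

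Since $\alpha$ is closed, its periods on $C_u$ are constant. This has two consequences. First, the classical discriminant of $f_u$, which is the modular discriminant of $(C_u,\eta_u)$, is a nonzero constant times $\gamma(u)^{12}$. Second, $\int_{C_u}|\eta_u|^2$ is a constant times $|\gamma(u)|^{-2}$. But $\eta_u\wedge du$ is a holomorphic top form on the orbifold $(D\setminus Y)/\CC^\times$, which is proper over $Y$. So $|\gamma|^{-2}$ is locally integrable, and $\gamma$ has no zeros.

Therefore every $C_u$ is smooth, with the same periods. Using translations, we see that the family $(C_u,\sO(1))$ is locally trivial, and hence so is the family of cones. So the vector fields tangent to $D$ span $T_pY$. By (F2), $T_pY$ is spanned by $Z$ and the tangent space of the leaf. As $\dim Y$ is odd, $p$ is elliptic.
\end{proof}

This completes the proof of Theorem~\ref{thm:local}, since on a fourfold every centre in $S$ is a curve.

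\subsection{Centres of codimension four and five}

By a \defn{Hamiltonian torus} in a conical chart we mean a torus $T$ acting faithfully on the fibres, containing the given $\CC^\times$, whose Lie algebra consists of fields $H_g$ with $g$ a Casimir of $\sO_Y$. We may take the coordinates $x_i$ to be eigenfunctions of $T$. The weight of $f$ is then the sum of their weights.

\begin{lemma}\label{lem:torus}
Let $T$ be a Hamiltonian torus of rank $r$.
\begin{enumerate}
\item The fixed locus of a nontrivial one-parameter subgroup lies in $D$. If the weights of the subgroup are nonnegative, this locus is a branch of a centre.
\item Suppose that, up to graded isomorphism, $f_u$ depends only on the value at $u$ of a holomorphic map from $Y$ to a manifold of dimension $k$. Then $r\le k+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero element $H_g$ of the Lie algebra is nonzero on every fibre, so $dg$ vanishes nowhere. Hence the zeros of $H_g$ lie in $D$. Nonnegative weights define a monomial valuation whose value on $f$ is the sum of the weights, so this valuation is a place. This proves the first statement.

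It also shows that the leaves in $Y$ have codimension at least $r$ in $Y$. In the situation of the second statement, near a general point, the vector fields tangent to the fibres of the map lift to vector fields tangent to $D$. By (F2), the leaves have codimension at most $k+1$ in $Y$.
\end{proof}

\begin{lemma}\label{lem:spread}
In a conical chart, let $B$ be a branch of a centre with $\dim B=\dim Y+1$, and let $p'$ be a general point of $B$. Suppose that near $p'$, the field $H_g$ generates a $\CC^\times$-action with nonnegative weights and fixed locus $B$. Then near the image of $p'$ in $Y$ there is a Casimir $g'$ of $\sO_Y$ that agrees with $g$ on $B$, and $H_{g'}$ generates a $\CC^\times$-action on the fibres.
\end{lemma}

\begin{proof}
The function $g|_B$ is a Casimir of $B$. Near $p'$, the fibres of $B\to Y$ are orbits of $H_w$, so $g|_B$ descends to a function $g'\in\sO_Y$. Its brackets with $\sO_Y$ lie in $\sO_Y$ and vanish on $B$, so they vanish. Since $g'-g$ vanishes on $B$, the field $H_{g'-g}$ raises the weight filtration of $H_g$. By Lemma~\ref{lem:circle}, the flow of $H_{g'}$ is periodic near $p'$. It is complete, so it is periodic everywhere.
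\end{proof}

Now suppose that $m\ge4$, that $T$ has rank $m-2$, and that a subgroup $\lambda\cong\CC^\times$ has as its fixed locus a branch $W=\{x_1=x_2=x_3=0\}$ of $S$. Call the other fibre coordinates $s_1,\dots,s_{m-3}$, and fix a general $u\in Y$. By (F5), $\lambda$ is the only subtorus fixing $W$. So $T$ acts transitively on the points of $W$ in this fibre at which all $s_i\ne0$. The slice where all $s_i=1$ meets $D$ in the cone over an elliptic curve $C\subset\PP(a,b,c)$. Let $T_1\supset\lambda$ be the stabilizer of the slice. The order of vanishing along $s_i=0$ restricts to a toric valuation $v_i$ on the field of $T$-invariant rational functions on the fibre.

\begin{lemma}\label{lem:toric}
We have $T_1=\lambda$, and at least $m-3$ distinct coordinate points of $\PP(a,b,c)$ lie on $C$ and are centres of valuations $v_i$. Each such $v_i$ gives weight one to a local parameter of $C$, and some weight $c_i$ to its local equation. Locally on $Y$, the positions of these points on $(C,\sO(1))$ determine $f_u$ up to graded isomorphism.
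\end{lemma}

\begin{proof}
The finite group $G=T_1/\lambda$ acts faithfully on $C$ and preserves $\alpha$, so it acts freely, by translations. Hence $\bar C=C/G$ is a smooth anticanonical curve in the smooth locus of the toric surface $Q=\PP(a,b,c)/G$. The two-form on $Q$ with a pole on $\bar C$ is the toric volume form multiplied by $x_1x_2x_3\prod s_i/f$. This function vanishes to order one along $s_i=0$. So $v_i$ has log discrepancy one for $(Q,\bar C)$, and there are three possibilities:
\begin{enumerate}
\item[(i)] $v_i$ is the order along a curve $x_j=0$ of $Q$;
\item[(ii)] $v_i$ is one of the finitely many crepant divisors over the Du Val points of $Q$;
\item[(iii)] $v_i$ is centred at a point of $\bar C$, with weights $(1,c_i)$ as in the statement.
\end{enumerate}
In case (i), $T$ contains the subgroup that scales $x_j$ and $s_i$ inversely, so $f$ involves these variables only through $x_js_i$. Since $f$ is irreducible, it does not vanish on the fixed locus $x_j=s_i=0$. This contradicts Lemma~\ref{lem:torus}.

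Let $k$ be the number of distinct points arising in case (iii). Take two nearby fibres for which these points have the same positions. The isomorphism between the marked polarized curves lifts to a $T_1$-equivariant automorphism of the slice, close to the identity, which identifies the two cones and preserves every $v_i$. Extend it $T$-equivariantly to the locus $\prod s_i\ne0$. It preserves the order along $s_i=0$ of the invariant functions, of the $s_j$, and of the equation of $D$. The weights of the $s_j$ and of $f$ span the characters of $T$ rationally, so it preserves the order of every function. It therefore extends to an automorphism of $\CC^m$.

Lemma~\ref{lem:torus} now gives $k\ge m-3\ge1$. The centre of a toric valuation is torus-invariant, so $C$ contains a coordinate point. This point is fixed by $G$, and hence $G$ is trivial.
\end{proof}

\begin{proposition}\label{prop:codim4}
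Let $B$ be a centre of codimension four, and take a conical chart at a general point of $B$.
\begin{enumerate}
\item There is a Hamiltonian torus of rank two, and $S$ has exactly two branches $W_1,W_2$. They meet each fibre in coordinate axes. Their exceptional curves $C_1,C_2$ are identified by an isomorphism compatible with the maps $H_1(C_i,\ZZ)\to H_1(\tD,\ZZ)$.
\item Suppose that $W_1$ has type $\tE_8$, with normal coordinates $x,y,z$ of weights $1,2,3$. Then $P=(1:0:0)$ lies on $C_1$, and its position relative to $o_1$ is not constant on $B$. Either $W_2$ has type $\tE_7$, or else $W_2$ has type $\tE_8$, the curve $C_1$ is tangent to $z=0$ at $P$, and $o_2=-P$ in the group with origin $o_1$.
\item If $W_1$ has type $\tE_8$, then $B$ contains no centre of codimension five.
\end{enumerate}
\end{proposition}

\begin{proof}
1. For each branch $W_i$ of $S$, apply Lemma~\ref{lem:spread} to the function $w$ of (F4). We obtain a Casimir $w_i$ of $\sO_B$ with $dw_i=\theta$ on $W_i^\circ$, and an action $\lambda_i$ with fixed locus $W_i$. Together with the given $\CC^\times$, the action $\lambda_1$ generates a torus $T$ of rank two. Its four weights lie in an open half-plane. By Lemma~\ref{lem:torus}, each of the two extremal rays gives a smooth branch of a centre. This branch is not $D$, so it has codimension at least three, and the ray carries just one weight. Conversely, any branch of $S$ is fixed pointwise by a subtorus, and by (F5) it comes from an extremal ray. So there are exactly two branches, and $T$ is generated by $\lambda_1$ and $\lambda_2$.

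By Lemma~\ref{lem:toric}, a dense open subset of the hypersurface $f_u=0$ is a principal $T$-bundle over $C_i$, for $i=1,2$. This identifies $C_1$ with $C_2$. The group $\pi_1(T)$ is generated by cocharacters with positive weights. The corresponding loops bound holomorphic discs in $D$, which lift to $\tD$. So the map from the first homology of either bundle to $H_1(\tD,\ZZ)$ factors through the base curve, which gives the compatibility.

2. The only coordinate point that can lie on $C_1$ is $P$. Its position varies, by Lemmas~\ref{lem:torus} and~\ref{lem:toric}, so in general it is not a torsion point. Hence $y$ vanishes to order one on $C_1$ at $P$, and $z$ vanishes to order at most two. So the valuation has weights $(1,1)$ or $(1,2)$ on $(y/x^2,z/x^3)$. In the second case $C_1$ is tangent to $z=0$. The weights of $T$ satisfy
\[
\chi_y=2\chi_x-\chi_s,\qquad \chi_z=3\chi_x-c_1\chi_s,\qquad c_1\in\{1,2\}.
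\]
If $c_1=1$, then $W_2$ is the $y$-axis, and $\lambda_2$ has weights $(1,1,2)$ on $(x,z,s)$. If $c_1=2$, then $W_2$ is the $z$-axis, and $\lambda_2$ has weights $(1,2,3)$ on $(y,x,s)$. In this case $o_2$ is the zero of $y$ on $C_1$ other than $P$, which is $-P$.

3. Take a conical chart at a general point of such a centre, and a general point $p'$ on a branch of $B$. Apply Lemma~\ref{lem:spread} to $w_1+2w_2$ and $2w_1+w_2$. With the given $\CC^\times$, which moves $p'$, we obtain a Hamiltonian torus of rank three. Its Lie algebra contains a field $H_{w_1'}$ with $w_1'=w_1$ on $B$. The difference $H_{w_1'}-H_{w_1}$ raises the weight filtration at $p'$, so $H_{w_1'}$ has weights $(1,2,3,0,0)$ on the fibres. By Lemma~\ref{lem:torus} and (F5), its fixed locus is a branch of $S$ of type $\tE_8$. By Lemma~\ref{lem:toric}, the exceptional curve then contains two coordinate points of $\PP(1,2,3)$, which is impossible.
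\end{proof}

\section{Elliptic singularities on projective space}\label{sec:proj}

We now fix a Poisson structure $\sigma$ on $\PP^{2n}=\PP(V)$ as in Theorem~\ref{thm:main}, and put $N=2n+1$. The locus $S$ is nonempty, since $c_1c_2-c_3\neq0$.

\subsection{The Albanese map}

The structure $\sigma$ lifts to a quadratic Poisson structure $q$ on $V$ with zero divergence~\cite{Bondal,Pol97}. Let $\Eu$ be the Euler field of $V$. Then
\begin{equation}\label{eq:cone}
q+\partial_w\wedge\Eu
\end{equation}
is a log symplectic structure on $\CC\times V$. Its degeneracy divisor is the product of $\CC$ with the cone over $D$, which is normal. Its modular vector field is a nonzero constant multiple of $\partial_w$. Its centres are $\CC\times\{0\}$ and those coming from $\PP^{2n}$. By Proposition~\ref{prop:lc}, the cone over $S$ is Cohen--Macaulay, and hence connected in codimension one~\cite{Hartshorne}. So any two components of $S$ are joined by a chain of components that meet in centres of codimension four.

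\begin{proposition}\label{prop:alb}
The Albanese variety of $\tD$ is an elliptic curve $E$, and the Albanese map $\pi:\tD\to E$ is an isomorphism on the exceptional curve of every elliptic point.
\end{proposition}

\begin{proof}
A general surface section $D\cap\PP^3$ is simply connected, and its singularities are simple elliptic. So the first homology of its resolution is generated by that of the exceptional curves. By the Lefschetz theorem, the same holds for $H_1(\tD,\ZZ)$. By Proposition~\ref{prop:codim4} and the connectedness above, all of these curves $C$ have the same image in $H_1(\tD,\ZZ)$. So each map $H_1(C,\ZZ)\to H_1(\tD,\ZZ)$ is surjective. It is injective because $\alpha|_C\ne0$.
\end{proof}

For a component $W$ of $S$, define a morphism $\mu:W^\circ\to E$ by summing the images under $\pi$ of the points of a divisor in $|\sO_C(1)|$. In type $\tE_8$ this is $\mu=\pi(o)$. Since $\alpha$ is pulled back from $E$, (F4) shows that $\theta$ is a nonzero constant multiple of $\mu^*dt$, where $dt$ is an invariant form on $E$.

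\subsection{Singularities of type \texorpdfstring{$\tE_8$}{E8}}

\begin{lemma}\label{lem:noboundary}
A component of $S$ of type $\tE_8$ contains no centre of codimension four.
\end{lemma}

\begin{proof}
Let $B$ be such a centre. By Proposition~\ref{prop:codim4}, the set $B\setminus B^\circ$ has codimension at least two in $B$. So a general complete intersection curve $\Gamma\subset B$ lies in $B^\circ$. In the notation of that proposition, put $h=\pi(P)-\pi(o_1)\in E$. We will show that $h$ is constant along $\Gamma$, contradicting the fact that the position of $P$ varies.

The maps $\mu$ of the two branches give a two-valued algebraic map $\{\mu_1,\mu_2\}$ from $B$ to $E$. Suppose that local monodromy near $p\in B^\circ$ does not exchange the branches. Then each $\mu_i$ is a meromorphic map from a smooth germ to $E$, so it is holomorphic at $p$. Hence the functions $w_i$, and with them the torus $T$, extend to the conical chart at $p$. In this chart, $W_1\setminus B$ consists of elliptic points by Proposition~\ref{prop:codim3}. So the curve $C_1$ is smooth in the fibre over $p$ too. It contains $P=(1:0:0)$, and $P\ne o_1$. Thus $h$ is holomorphic and nonzero at $p$.

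If $W_2$ has type $\tE_7$, the branches are never exchanged. Then $h$ maps the compact curve $\Gamma$ to $E\setminus\{0\}$, so it is constant.

If $W_2$ has type $\tE_8$, then $h=\mu_1-\mu_2$. This is a morphism to $E$ from the normalized double cover of $\Gamma$ given by the choice of a branch. It vanishes at the ramification points. As $\Gamma$ is general, the branches are not exchanged near any of its other points. At those points $C_1$ is tangent to $z=0$ at $P$, by continuity. So it is transverse to $y=0$, and $P$ is not a point of order two. Hence $h$ omits the points of order two, and is again constant.
\end{proof}

\begin{theorem}\label{thm:noE8}
No component of $S$ has type $\tE_8$.
\end{theorem}

\begin{proof}
Suppose that one does. By Lemma~\ref{lem:noboundary} and connectedness, it is all of $S$, and there are no centres of codimension four.

The structure~\eqref{eq:cone} then has a centre of codimension five. For $n=2$, take $\CC\times\{0\}$. For $n\ge3$, a general section $S\cap\PP^5$ would otherwise be a smooth surface carrying the nonzero one-form $\theta$. This is impossible, because an arithmetically Cohen--Macaulay surface has $H^1(\sO)=0$.

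Take a general fibre $\CC^5$ of a conical chart along this centre, with coprime weights $a_i$ of sum $\kappa$. It meets the singular locus in a surface $\Sigma$ that is Cohen--Macaulay and smooth off the origin, hence normal. Restricting (F1) to the fibre, the singular scheme has Hilbert series
\[
\Big(1-\sum t^{\kappa-a_i}+\sum t^{\kappa+a_i}-t^{2\kappa}\Big)\Big/\prod(1-t^{a_i}).
\]
Comparing leading terms at $t=1$ gives
\begin{equation}\label{eq:degree}
\tfrac13\Big(\kappa^3-\sum a_i^3\Big)=10\deg\Sigma,
\end{equation}
where the degree of a complete intersection is the product of the degrees of its equations.

The canonical volume form on the elliptic locus gives an invariant nonvanishing two-form on $\Sigma\setminus0$. Contracting with the Euler field gives a nonvanishing one-form on the quotient orbifold. So the quotient is an elliptic curve, and all stabilizers have the same order $r$. The coordinate ring of $\Sigma$ is thus the section ring of a line bundle of some degree $e$ on this curve, with all degrees multiplied by $r$. Its embedding dimension is $\max(3,e)$, so $e\le5$.

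A generator of the stabilizer preserves $o$ and $\alpha$, so it acts trivially on the exceptional curve. Hence it acts on the normal space of $\Sigma$ with eigenvalues $(\zeta,\zeta^2,\zeta^3)$, where $\zeta$ has order $r$.

\emph{Case $e=5$.} All weights are one, and~\eqref{eq:degree} reads $40=50$.

\emph{Case $e=4$.} The weights are $(r,r,r,r,k)$, and $\Sigma$ is cut out by two quadrics and the last coordinate. Two normal eigenvalues are trivial, so $r=1$. Then~\eqref{eq:degree} reads $k^2-6k+5=0$. If $k=5$, then $\kappa=9$, and $f$ is singular along the last coordinate axis, which is not in $\Sigma$. If $k=1$, the coefficient of $y^3$ in the normal form exhibits $\sO(5)$ as the cube of a line bundle on the quartic curve. But its degree is $20$.

\emph{Case $e\le3$.} Three weights are $r(1,1,1)$, $r(1,1,2)$ or $r(1,2,3)$. Let $\delta$ be their sum, and let $k,l$ be the other two weights. Then $\Sigma$ is a complete intersection of degrees $(\delta,k,l)$. One normal eigenvalue is trivial, so $r\le3$. Equation~\eqref{eq:degree} becomes
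\[
10\delta kl=(\delta+k)(\delta+l)(k+l)+\gamma,\qquad(\delta,\gamma)=(3r,8r^3),\ (4r,18r^3)\text{ or }(6r,60r^3).
\]
Put $j=k+l$ and $\nu=10\delta-j$, so that $\nu kl=\delta j(\delta+j)+\gamma$. Since $4kl\le j^2$, we get $4\delta<\nu<10\delta\le180$. Reducing modulo $\nu$ shows that $\nu$ divides $110\delta^3+\gamma$. This number is $2r^3\cdot1489$, $2r^3\cdot3529$ or $60r^3\cdot397$, and in each case the last factor is prime. The remaining possibilities are as follows.
\[
\begin{array}{c|c|c}
(\delta,\gamma)&\nu&j^2-4kl\\ \hline
(9,216)&54&200\\
(12,486)&54&-256\\
(6,60)&30&28\\
(12,480)&60,\ 80,\ 96&112,\ 328,\ 124\\
(18,1620)&81,\ 90,\ 108,\ 135,\ 162&-575,\ 252,\ 804,\ 465,\ -4
\end{array}
\]
But $j^2-4kl=(k-l)^2$, and no entry in the last column is a square.
\end{proof}

\section{Feigin--Odesskii structures and Fano fourfolds}\label{sec:FO}

The residue of~\eqref{eq:cone} is invariant under translation in $w$ and under scaling, and it annihilates $\Eu$. By Lemma~\ref{lem:extend} and Proposition~\ref{prop:alb}, it is a linear combination of $dw$ and $\pi^*dt$. The first coefficient is nonzero because $\alpha(Z)\ne0$, and the second is nonzero by (F3). Dividing the $w$-line by a suitable lattice, we obtain a log symplectic structure on
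\[
X=E\times V
\]
whose residue is a multiple of the pullback of $dt$ under the rational map $(e,v)\mapsto e+\pi(v)$.

Until Section~\ref{sec:proof}, the symbols $\sigma,D,S,\tD$ refer to this manifold $X$, and $\pi:\tD\to E$ denotes the new map. It is invariant under Hamiltonian flows, and is an isomorphism on the exceptional curves. The canonical sheaves of $X$ and $D$ are trivial. Put $\hE=\operatorname{Pic}^0(E)$. We use the same letter for a line bundle $L\in\hE$ and its pullback to $\tD$.

\subsection{Vanishing theorems}

\begin{proposition}\label{prop:vanL}
If $L\in\hE$ is nontrivial, then $R^i\rho_*L=0$ for all $i>0$.
\end{proposition}

\begin{proof}
We use Takegoshi's theorem~\cite{Takegoshi}: for a surjective projective morphism from a connected complex manifold, and a unitary flat bundle $L$, all higher direct images of $\sK\otimes L$ are torsion-free. In particular, $R\rho_*(\sK_{\tD}\otimes L)$ is a sheaf. It is Grothendieck dual to $R\rho_*L^{-1}$. So wherever the proposition holds for $L$ and $L^{-1}$, these sheaves are Cohen--Macaulay, hence reflexive, and the trivialization of $\sK_D$ gives an isomorphism
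\begin{equation}\label{eq:KL}
R\rho_*(\sK_{\tD}\otimes L)\cong R\rho_*L .
\end{equation}
Both sides are independent of the resolution. Since quotient singularities are rational, they can also be computed with orbifold resolutions.

We argue by induction on the codimension $m$ of the minimal centre $Y$ through a point, the case of a smooth point being clear. In a conical chart, \eqref{eq:KL} holds on $D\setminus Y$, and hence on $M=(D\setminus Y)/\CC^\times$. Let $\tM$ be an orbifold resolution of $M$ to which $\pi$ descends, and let $g:\tM\to Y$ be the projection. We may take $\tD$ to be the total space of $\sO(-1)$ over $\tM$. Pulling~\eqref{eq:KL} back from $M$ gives $R\rho_*L\cong R\rho_*(\sK_{\tD}(\tM)\otimes L)$. By the adjunction sequence,
\[
R^i\rho_*L\cong R^ig_*(\sK_{\tM}\otimes L)\qquad(i>0).
\]
The right-hand side is torsion-free on $Y$, so it is enough to treat a general fibre. If $m=3$, this fibre is a copy of $E$, on which $L$ has no cohomology.

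Let $m>3$. The coarse space of a general fibre of $M$ is a normal projective variety with trivial canonical divisor. It is not canonical, because the fibre meets $S\setminus Y$. Let $U$ be a log resolution of it, and write $K_U=A-\Delta$, where $A$ and $\Delta$ are effective, exceptional and without common components. By~\eqref{eq:KL}, we have an isomorphism $H^i(U,\sK_U\otimes L)\to H^i(U,L)$. It factors through $H^i(U,L(-\Delta))$, because $L(A-\Delta)$ and $L(-\Delta)$ have the same direct image by the negativity lemma. So every class in $H^i(U,L)$ vanishes on every component of $\Delta$.

By Koll\'ar and Larsen~\cite[\S1]{KL}, a projective variety with trivial canonical divisor and noncanonical singularities is uniruled. Free rational curves on $U$ have negative canonical degree, so they meet $\Delta$. Hence some component $\Delta_0$ dominates the base of the maximal rationally connected fibration of $U$. Holomorphic forms with values in $L^{-1}$ are generically pulled back from this base, so they restrict injectively to $\Delta_0$. By complex conjugation, $H^i(U,L)\to H^i(\Delta_0,L)$ is injective. Therefore $H^i(U,L)$ and $H^i(U,\sK_U\otimes L)$ vanish.
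\end{proof}

\begin{proposition}\label{prop:vanO}
We have $R^i\rho_*\sO_{\tD}=0$ for $i\ge2$, and $R^1\rho_*\sO_{\tD}$ is generated by the pullback $\epsilon$ of a nonzero class in $H^1(E,\sO_E)$.
\end{proposition}

\begin{proof}
Since $D$ is Gorenstein and log canonical, and fails to be log terminal exactly along $S$, the sheaf $\rho_*\sK_{\tD}\subset\sK_D\cong\sO_D$ is the ideal of $S$. As $S$ is Cohen--Macaulay of codimension two in $D$, duality gives the vanishing, and also $R^1\rho_*\sO\cong\sK_S$.

The class $\epsilon$ gives a map $\sO_S\to\sK_S$ of Cohen--Macaulay sheaves, so it suffices to show that it is an isomorphism in codimension one. At elliptic points this follows from Proposition~\ref{prop:alb}. At a general point of a centre $B$ of codimension four, $S$ is the product of $B$ and a node, so $\sK_S$ has a generator that is invariant under the conical action. The class $\epsilon$ is also invariant. It is therefore the generator times a function on $B$, and this function is nonvanishing because $\epsilon$ generates off $B$.
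\end{proof}

\subsection{A self-dual family of complexes}

Let $\sP$ be the pullback to $\tD\times\hE$ of the normalized Poincar\'e bundle. Let $i:X\to X\times\hE$ be the inclusion over $0\in\hE$, and write $[0]$ for this divisor. Define a complex $\sF$ on $X\times\hE$ by the triangle
\[
\sF\to R\rho_*\sP\oplus i_*\sO_X\to i_*R\rho_*\sO_{\tD}.
\]
Away from $S\times\hE$, it is the line bundle on the divisor $\Theta=(D\times\hE)+[0]$ obtained by gluing $\sP$ to $\sO_X$. Let $\iota$ be the inversion of $\hE$, and for any complex put
\[
\mathcal{G}^\dagger=\iota^*R\mathcal{H}om(\mathcal{G},\sO(-\Theta))[1].
\]

\begin{proposition}\label{prop:F}
The complex $\sF$ is a sheaf of projective dimension one. It is preserved by Hamiltonian flows, and there is a symmetric isomorphism $\sF\cong\sF^\dagger$.
\end{proposition}

\begin{proof}
There is a triangle $R\rho_*\sP(-[0])\to\sF\to i_*\sO_X$. By Propositions~\ref{prop:vanL} and~\ref{prop:vanO} and base change, $R^j\rho_*\sP=0$ for $j\ge2$. For the same reason, $R^1\rho_*\sP$ is supported on $[0]$ and restricts there to $R^1\rho_*\sO$. After this restriction, the connecting map of the triangle sends $1$ to the Kodaira--Spencer class of $\sP$, which is a nonzero multiple of $\epsilon$. So the connecting map is surjective, and $\sF$ is a sheaf.

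The duals of the outer terms of the triangle are concentrated in degree one, since $R\rho_*(\sK_{\tD}\otimes\sP^{-1})$ is a sheaf. Hence the same is true of the dual of $\sF$, and $\sF$ has projective dimension one. So $\sF$ and $\sF^\dagger$ are Cohen--Macaulay sheaves, and are determined by their restrictions to the complement of $S\times\hE$. There, $\sF$ is constructed canonically from $D$ and $\pi$, and the self-duality is the symmetric isomorphism $\iota^*\sP\cong\sP^{-1}$.
\end{proof}

Write $\sF_p$ for the derived restriction of $\sF$ to $\{p\}\times\hE$, and put
\[
\sC=R(\mathrm{pr}_X)_*R\mathcal{H}om(\sF,\sF).
\]
This is a perfect complex on $X$ of Tor-amplitude $[-1,2]$, whose fibre at $p$ computes $\Ext^\bullet(\sF_p,\sF_p)$. Transposition with respect to the self-duality splits it into eigenspaces, $\sC=\sC^+\oplus\sC^-$. The Atiyah class of a dual complex is minus the transposed class. So the Kodaira--Spencer map of $\sF$ is a morphism
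\[
\KS:\sT_X\to\sC^-[1].
\]

\begin{lemma}\label{lem:obstruction}
If $p$ is an elliptic point of type $\tE_6$ or $\tE_7$, then $\Ext^2(\sF_p,\sF_p)^-=0$.
\end{lemma}

\begin{proof}
Restrict $\sF$ to a transversal slice $\CC^3$, where it is a graded module. It vanishes in degrees $\le0$. For $0<k<\kappa$, its part of degree $k$ is the Fourier--Mukai transform $\sH_k$ of $\sO_C(k)$. This is a stable bundle of degree $-1$ and rank $\deg\sO_C(k)$. The complex $\sF_p$ is computed by the Koszul complex, and splits by degree as $\bigoplus K_j$. Self-duality exchanges $K_j$ and $K_{\kappa-j}$. In particular,
\[
K_1=\sH_1,\qquad K_{\kappa-1}=\sH'[1],\qquad\text{where }\sH'=\iota^*\sH_1^\vee(-[0]).
\]
In type $\tE_6$ there are no other pieces. The slopes of $\sH_1$ and $\sH'$ are $-\frac13$ and $-\frac23$, so $\Ext^2(\sF_p,\sF_p)=\Ext^1(\sH',\sH_1)=0$.

In type $\tE_7$, the remaining piece $K_2$ is the cone of $\sH_1^{\oplus2}\to\sH_2$. This map is generically an isomorphism by the base-point-free pencil trick, so $K_2$ is a torsion sheaf. Again $\Ext^2(\sF_p,\sF_p)=\Ext^1(\sH',\sH_1)$, but now both bundles have slope $-\frac12$. The class $\KS(\partial_z)$ lowers the degree by two, so it is a map $\phi:\sH'\to\sH_1$. Over a general point of $\hE$, the module $\sF$ is presented by a $2\times2$ matrix with determinant $f$, and $\phi$ is its coefficient of $z$. Since $z^2$ occurs in $f$, the map $\phi$ is nonzero, and hence an isomorphism. Therefore $\Ext^1(\sH',\sH_1)=\phi\cdot H^1(\hE,\sO)$. Transposition acts by $-1$ on $\phi$, and by $\iota^*=-1$ on $H^1(\hE,\sO)$. So it acts on this space by $+1$.
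\end{proof}

\begin{theorem}\label{thm:KS}
Locally on $X$, the map $\KS$ extends to a quasi-isomorphism from the complex $\sigma^\sharp:\Omega^1_X\to\sT_X$, placed in degrees $-1$ and $0$, to $\sC^-[1]$.
\end{theorem}

\begin{proof}
Hamiltonian flows preserve $\sF$, so $\KS\circ\sigma^\sharp$ is locally zero. Hence $\KS$ extends locally to a morphism from the stated complex. Its cone $\sQ$ has Tor-amplitude $[-2,1]$. We use the acyclicity lemma~\cite{PSz} in the following form: on a smooth variety, a complex of vector bundles of length $\ell$ that is exact outside a set of codimension greater than $\ell$ is exact.

If $p\notin D$, then $\sF_p$ is the skyscraper sheaf at $0$. Transposition fixes its identity map. It also acts trivially on $\Ext^1$, because $\dagger$ takes the skyscraper at $t$ to the one at $-t$. So $\sC^-$ and $\sQ$ vanish off $D$. By semicontinuity, $\Ext^1(\sF_p,\sF_p)^+\ne0$ for all $p\in X$.

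If $p\in D\setminus S$, extend $\pi$ to a neighbourhood of $p$ in $X$. There $\sF$ is the cokernel of $f:\sP(-[0])\to\sP$, and $\sF_p=L\oplus L(-[0])[1]$ for a line bundle $L$ of degree zero. The groups $\Ext^0$ and $\Ext^1$ have dimension three, and the others vanish. The map $\KS$ has rank at least two: a tangent vector to $D$ outside $\ker\alpha$ deforms $L$, and a normal vector gives a nonzero map $L(-[0])\to L$. So $\dim\Ext^1(\sF_p,\sF_p)^-=2$, and $\KS$ is surjective. Hence $\sC^-$ is represented by a $2\times2$ matrix that vanishes along $D$. Its cokernel surjects onto $\sO_D^{\oplus2}$, and is a quotient of $\operatorname{coker}\sigma^\sharp\cong\sO_D^{\oplus2}$. So the two cokernels agree, and $\sQ$ vanishes off $S$.

Near an elliptic point, $\sQ$ has Tor-amplitude $[-2,0]$, by Theorem~\ref{thm:noE8} and Lemma~\ref{lem:obstruction}. Since $S$ has codimension three, $\sQ$ vanishes there. The remaining points have codimension at least four by Proposition~\ref{prop:codim3}, while $\sQ$ has length at most three. So $\sQ=0$.
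\end{proof}

\subsection{Projective space}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Poisson structure of $X=E\times V$ vanishes at $p=(0,0)$. So Theorem~\ref{thm:KS} gives an isomorphism
\begin{equation}\label{eq:tangent}
\KS:T_0E\oplus V\longrightarrow\Ext^1(\sF_p,\sF_p)^-,
\end{equation}
which is equivariant for the scaling of $V$. Decompose $\sF_p=\bigoplus K_j$ by degree. Self-duality exchanges $K_j$ and $K_{N-j}$. Since $N$ is odd, the part of~\eqref{eq:tangent} of degree zero reads
\[
T_0E\cong\bigoplus_{j<N/2}\Ext^1(K_j,K_j).
\]
By Serre duality, $\Ext^1(K_j,K_j)$ is dual to $\Hom(K_j,K_j)$. So exactly one $K_j$ with $j<N/2$ is nonzero, and it is simple. The image of $V$ lowers degrees by one, so $N-2j=1$, that is, $j=n$.

Thus $\sE=K_n$ is the lowest graded piece of $\sF|_{V\times\hE}$, and it generates this module. It has positive rank, since the support of $\sF$ dominates $\hE$. Being simple, it is a stable vector bundle. We have $K_{n+1}=\sE'[1]$ with $\sE'=\iota^*\sE^\vee(-[0])$. So there is a resolution
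\[
0\to\sO_V\boxtimes\sE'\xrightarrow{\ \Psi\ }\sO_V\boxtimes\sE\to\sF|_{V\times\hE}\to0,
\]
where $\Psi$ depends linearly on $V$. The divisor of $\det\Psi$ is the restriction of $\Theta$. Hence $\sE$ has rank $N$, and $\deg\sE-\deg\sE'=1$, which gives $\deg\sE=-n$. By stability and Riemann--Roch, $\Hom(\sE',\sE)$ has dimension $N$. The linear map $\Psi:V\to\Hom(\sE',\sE)$ is injective by~\eqref{eq:tangent}, so it is an isomorphism.

We have identified the original degeneracy divisor in $\PP^{2n}$ with the locus of maps of zero determinant in $\PP\Hom(\sE',\sE)$. Stable bundles of the same coprime rank and degree differ by a line bundle of degree zero~\cite{Atiyah}, and twisting $\sE$ by such a bundle twists $\sE'$ by the same one. So the degeneracy divisor is determined by $E$ up to projective equivalence.

This conclusion applies in particular to the Feigin--Odesskii structure $q_{2n+1,1}$ of the curve $E$. Its degeneracy divisor is the secant hypersurface~\cite[\S8]{GP}, which is normal and is resolved by a projective bundle over the $n$th symmetric power of $E$~\cite{vBH}. So its Albanese variety is $E$, and we may assume that the two Poisson structures have the same degeneracy divisor. By Lemma~\ref{lem:extend} and Proposition~\ref{prop:alb}, the residues of the two log symplectic forms are proportional. As $\PP^{2n}$ has no holomorphic two-forms, the forms themselves are proportional. The Feigin--Odesskii family is closed under rescaling, so this proves the theorem.
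\end{proof}

\subsection{Fano fourfolds}

\begin{corollary}\label{cor:fourfolds}
There is no log symplectic structure with normal degeneracy divisor on a smooth quadric fourfold, or on the product of $\PP^1$ with a smooth Fano hypersurface in $\PP^4$. A smooth cubic fourfold carries such a structure if and only if, in suitable coordinates, its equation is $g_1(x_0,x_1,x_2)=g_2(x_3,x_4,x_5)$.
\end{corollary}

The arXiv version of~\cite{Pym} states that no smooth cubic fourfold occurs. The argument given there extends an anticanonical divisor with multiplicity three along a smooth curve to a cubic in $\PP^5$ with the same property. That step uses the vanishing of $H^1$ of the ideal sheaf of the curve, which holds only if the curve is connected.

\begin{proof}
By Theorem~\ref{thm:local}, all singular points are elliptic. The first assertion therefore follows from the numerical argument in~\cite[\S5.1]{Pym}. On a cubic, the same argument shows that the singular locus is an elliptic sextic or a pair of disjoint plane cubics, of type $\tE_6$. The sextic is connected, and is excluded in~\cite[\S5.3]{Pym}.

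For two plane cubics, apply the extension to each curve separately. We get cubic forms $g_1,g_2$ that both cut out $D$, where $g_i$ is a cone whose vertex contains the plane of the $i$th curve. After rescaling, $g_1-g_2$ vanishes on the fourfold. If $g_1=g_2$, this form involves at most two variables, since the planes are distinct. Then $D$ is a sum of three hyperplane sections, contrary to normality. So $g_1-g_2$ is the equation of the fourfold, and smoothness forces the two triples of variables to be independent.

Conversely, let $q$ be the sum of the Jacobian Poisson structures of $g_1$ and $g_2$ on $\CC^3\times\CC^3$. Both $g_i$ are Casimirs, so $q$ induces a Poisson structure on the fourfold $g_1=g_2$. Under the standard volume form, $\Eu\wedge q^2$ corresponds to a nonzero multiple of $g_1\,dg_2-g_2\,dg_1$, which equals $g_1\,d(g_2-g_1)$ along the fourfold. So the degeneracy divisor is $g_1=g_2=0$. It is singular only along the two plane cubics, and hence it is normal.
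\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{Ambro} F.~Ambro, \emph{Basic properties of log canonical centers}, in: Classification of algebraic varieties, Eur. Math. Soc., 2011.

\bibitem{Atiyah} M.~F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. \textbf{7} (1957).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{Bondal} A.~Bondal, \emph{Non-commutative deformations and Poisson brackets on projective spaces}, MPI preprint 93-67, 1993.

\bibitem{vBH} H.-C. Graf v.~Bothmer and K.~Hulek, \emph{Geometric syzygies of elliptic normal curves and their secant varieties}, Manuscripta Math. \textbf{113} (2004).

\bibitem{FO89} B.~Feigin and A.~Odesskii, \emph{Sklyanin's elliptic algebras}, Funct. Anal. Appl. \textbf{23} (1989).

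\bibitem{FO98} B.~Feigin and A.~Odesskii, \emph{Vector bundles on an elliptic curve and Sklyanin algebras}, in: Topics in quantum groups and finite-type invariants, Amer. Math. Soc., 1998.

\bibitem{GP} M.~Gualtieri and B.~Pym, \emph{Poisson modules and degeneracy loci}, Proc. London Math. Soc. \textbf{107} (2013).

\bibitem{Harder} A.~Harder, \emph{Mixed Hodge structures in log symplectic geometry}, arXiv:2005.11367.

\bibitem{Hartshorne} R.~Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962).

\bibitem{HP} Z.~Hua and A.~Polishchuk, \emph{Shifted Poisson structures and moduli spaces of complexes}, Adv. Math. \textbf{338} (2018).

\bibitem{Kol07} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, in: Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007.

\bibitem{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

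\bibitem{KK} J.~Koll\'ar and S.~Kov\'acs, \emph{Log canonical singularities are Du Bois}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{KL} J.~Koll\'ar and M.~Larsen, \emph{Quotients of Calabi--Yau varieties}, in: Algebra, arithmetic, and geometry, Vol.~II, Birkh\"auser, 2009; arXiv:math/0701466.

\bibitem{LP} R.~Lima and J.~V. Pereira, \emph{A characterization of diagonal Poisson structures}, Bull. London Math. Soc. \textbf{46} (2014).

\bibitem{MSS} L.~Ma, K.~Schwede and K.~Shimomoto, \emph{Local cohomology of Du Bois singularities and applications to families}, Compos. Math. \textbf{153} (2017); arXiv:1605.02755.

\bibitem{MPS} M.~Matviichuk, B.~Pym and T.~Schedler, \emph{A local Torelli theorem for log symplectic manifolds}, arXiv:2010.08692.

\bibitem{PSz} C.~Peskine and L.~Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973).

\bibitem{Pol97} A.~Polishchuk, \emph{Algebraic geometry of Poisson brackets}, J. Math. Sci. \textbf{84} (1997).

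\bibitem{Pol98} A.~Polishchuk, \emph{Poisson structures and birational morphisms associated with bundles on elliptic curves}, Int. Math. Res. Not. (1998).

\bibitem{Pym} B.~Pym, \emph{Elliptic singularities on log symplectic manifolds and Feigin--Odesskii Poisson brackets}, Compos. Math. \textbf{153} (2017). Section numbers refer to arXiv:1507.05668.

\bibitem{PS} B.~Pym and T.~Schedler, \emph{Holonomic Poisson manifolds and deformations of elliptic algebras}, arXiv:1707.06035.

\bibitem{Saito74} K.~Saito, \emph{Einfach-elliptische Singularit\"aten}, Invent. Math. \textbf{23} (1974).

\bibitem{Saito80} K.~Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{27} (1980).

\bibitem{vSS} D.~van Straten and J.~Steenbrink, \emph{Extendability of holomorphic differential forms near isolated hypersurface singularities}, Abh. Math. Sem. Univ. Hamburg \textbf{55} (1985).

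\bibitem{Takegoshi} K.~Takegoshi, \emph{Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms}, Math. Ann. \textbf{303} (1995).

\end{thebibliography}
\end{document}
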